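\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[paper=a4paper, margin=3cm]{geometry}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Definition}[Theorem]{Definition}

\def\RR{\mathbb{R}}
\def\EE{\mathbb{E}}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Var}{Var}

\begin{document}
\title{Facets of typical and random $0/1$-polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$0/1$-polytope, random polytope, number of facets, volume}

\begin{abstract}
Random $0/1$-polytopes were the first $0/1$-polytopes known to have superexponentially many facets, and Ziegler asked how many they actually have. Let $P_{n,p}$ be the convex hull of a random subset of $\{0,1\}^n$ of density $p$, and let $N=p2^n$. For constant $p$ we estimate the number of facets and the volume: almost every $0/1$-polytope has $2^n n^{(1/2+o(1))\log_2 n}$ facets and volume $1-(1/2+o(1))3^n/n!$. For all $N\ge 2n$ with $p\le \exp(-\log^{12}n)$ we determine the number of facets up to a factor $e^{O(n)}$. For polynomially or subexponentially many points the answer is $(\Theta(\log (N/n)))^{n/2}$.
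\end{abstract}

\maketitle

\section{Introduction}

A $0/1$-polytope is the convex hull of a set of vertices of the cube $[0,1]^n$. Such polytopes encode the feasible solutions of combinatorial optimization problems, and their facets are the inequalities needed to describe these solutions. The largest possible number of facets is now well understood. For large $n$ it is at most $30(n-2)!$ by Fleiner, Kaibel and Rote \cite{FKR}, and at least $(n-\lceil 2\log_2 n\rceil-1)!$ by a construction of Castillo and Ferroni \cite{CF}. For an introduction to the subject we refer to \cite{Zi}.

Less is known about a random $0/1$-polytope with $N$ vertices. Ziegler \cite[Section~3]{Zi} asked how many facets it has, naming $N=2n$, $n\log n$ and $n^2$ as examples. Dyer, F\"uredi and McDiarmid \cite{DFM} found the threshold at which it fills most of the cube. Building on their work, B\'ar\'any and P\'or \cite{BP} proved a superexponential lower bound on the number of facets, and compared the problem with the one for random points on a sphere \cite{BMT}. Gatzouras, Giannopoulos and Markoulakis \cite{GGM1,GGM2} obtained lower bounds of the form $(c\log N/\log n)^{n/2}$, which are only exponential when $N$ is polynomial in $n$. Friedland \cite{Fr} proved that the expectation is at least $(cn)^{n/2}$ when $N=\lfloor e^{\alpha n}\rfloor$ for a small constant $\alpha$. For other product measures, see \cite{BrP}. We know of no earlier upper bounds apart from the deterministic ones. Low-dimensional faces were studied in \cite{Ka}, and the graph in \cite{CDLS,GT}.

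In this paper we work with the polytope $P_{n,p}$ obtained by keeping every vertex of the cube independently with probability $p$. We put $q=1-p$ and $N=p2^n$. The choice $p=1/2$ gives the uniform distribution on all $0/1$-polytopes in $\RR^n$.

The paper is organized as follows. Section~\ref{prel} fixes the notation, and each later section proves one theorem.\\

Section~\ref{s3} leads to Theorem~\ref{constfacets}, which counts the facets at constant density:\\

{\bf Theorem.} For fixed $0<p<1$, with high probability the number of facets of $P_{n,p}$ is
$$2^n\, n^{(\frac12+o(1))\log_{1/q}n}.$$

Section~\ref{s4} leads to Theorem~\ref{constvolume}, which measures the part of the cube that is lost:\\

{\bf Theorem.} For fixed $0<p<1$, with high probability the volume of $P_{n,p}$ is
$$1-(1+o(1))\frac{q(2+2q)^n}{n!}.$$

Section~\ref{s5} leads to Theorem~\ref{smallfacets}, which answers Ziegler's question up to a factor $e^{O(n)}$. Here $h$ is the binary entropy function.\\

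{\bf Theorem.} Let $N\ge 2n$ and $p\le\exp(-\log^{12}n)$. Define $\rho\in(0,1/2]$ by $nh(\rho)=\log(1/p)$, and let $\kappa=\min\{\log(N/n),\rho n\}$. In expectation and with high probability, the number of facets of $P_{n,p}$ lies between
$$(c\kappa)^{n/2}\quad\text{and}\quad (C\kappa)^{n/2},$$
where $c,C>0$ are absolute constants.\\

When $\kappa$ is bounded, this only says that there are $e^{O(n)}$ facets. For $\exp(-\log^{12}n)<p=o(1)$ we prove the upper bound $(C\log n)^{6n}$, but we do not determine the order.

All three proofs describe $P_{n,p}$ through the corners of the cube that its facets remove. At constant density these corners are small, and we can list the ones that matter. At small density we count them by rounding their normal vectors, and a comparison of volumes shows that the count is sharp.

\section{Preliminaries}\label{prel}

Logarithms are natural, $n$ is large, and $[n]=\{1,\dots,n\}$. The letters $c,C$ denote positive constants that may change from line to line. They may depend on $p$ in Sections~\ref{s3} and~\ref{s4}, and they are absolute in Section~\ref{s5}. We write \emph{whp} for ``with probability tending to $1$ as $n\to\infty$''.

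\subsection{The random polytope}
Let $Q=\{0,1\}^n$, let $V\subset Q$ contain every point independently with probability $p$, and let $P=P_{n,p}=\conv V$. We denote by $f(P)$ the number of facets if $\dim P=n$, and we put $f(P)=0$ otherwise.

We always assume $N\ge 2n$. Then $\dim P=n$ whp. Indeed, $|V|\ge 3n/2$ whp. Given $|V|$, list its points in random order. An affine subspace of dimension $d$ contains at most $2^d$ points of $Q$. So the expected number of points that fail to raise the dimension, before it reaches $n$, is at most $\sum_{d<n}2^{d-n}/(1-2^{d-n})\le 2$, and Markov's inequality applies.

\subsection{Cuts}
\begin{Definition}
A \emph{cut} is a closed halfspace whose boundary is affinely spanned by points of $Q$ and whose interior meets $Q$. Its \emph{cap} is the set of points of $Q$ in its interior. A cut is \emph{active} if its cap is disjoint from $V$ and its boundary is spanned by points of $V$.
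\end{Definition}

If $\dim P=n$, the active cuts correspond bijectively to the facets of $P$ that are not contained in a facet of the cube. There are at most $2n$ other facets. After suitable reflections $x_j\mapsto 1-x_j$, every cut has the form
$$\{x: a\cdot x\le b\},\qquad a\in\RR^n_{\ge0},\quad b>0.$$

\subsection{Entropy, volume and probability}
Let $h(t)=-t\log t-(1-t)\log(1-t)$, and let $H(y)=\sum_j h(y_j)$ for $y\in[0,1]^n$. For $0<t\le u\le 1/2$ we have the elementary estimates
\begin{equation}\label{hfacts}
h(t/2)\le(1-c)h(t),\qquad \frac{h(t)}{\sqrt t}\le C\frac{h(u)}{\sqrt u},\qquad 2t^2\le \log 2-h(\tfrac12-t)\le 4t^2 .
\end{equation}

\begin{Theorem}[\cite{BF,CP,Gl}]\label{fewvertices}
The convex hull of $0$ and $m\ge n$ points of the Euclidean unit ball in $\RR^n$ has volume at most $\bigl(C\sqrt{\log(2m/n)}/n\bigr)^n$.
\end{Theorem}

We use the Berry--Esseen theorem in the following form. If $Z$ is a sum of independent centered variables bounded by $B$, with variance $\sigma^2>0$, then the distribution function of $Z/\sigma$ is within $B/\sigma$ of the standard normal one. We also use the inequality of van den Berg and Kesten \cite{BK}: the probability that two increasing events are witnessed by disjoint subsets of $V$ is at most the product of their probabilities.

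\section{Facets of $P_{n,p}$ for constant $p$}\label{s3}

Informally, a facet removes a missing vertex $v$, some of its missing neighbours, and little else. Its shape is nearly determined by the set $A$ of directions in which it cuts deeply. This set is a clique in the random graph formed by the missing points at distance two from $v$, so counting facets comes down to counting cliques.

Fix $0<p<1$ and $v\in Q$, and reflect the coordinates so that $v=0$. We identify points of $Q$ with subsets of $[n]$. A set is \emph{present} if it belongs to $V$, and \emph{missing} otherwise. For $a\in\RR^n_{\ge0}$ we write $a(S)=\sum_{j\in S}a_j$, and we call $S$ \emph{tight} if it is present and $a(S)=1$. The vector $a$ is \emph{basic} (at $v$) if $a(S)\ge1$ for all present $S$ and the tight sets span $\RR^n$. The last condition says that $a$ is the only solution of the equations given by its tight sets. Every basic vector defines an active cut $\{a\cdot x\le1\}$, and every active cut arises in this way for some $v$.

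Let $A(a)=\{j: a_j<1/2\}$. A set $A$ is \emph{admissible} if all its subsets with at most two elements are missing. For $|A|=k$ this has probability $q^{1+\binom{k+1}2}$.

\begin{Lemma}\label{structure}
Let $a$ be basic and $A=A(a)$. Then $A$ is admissible, and for $j\notin A$ we have
\begin{equation}\label{outer}
a_j=\max\bigl(\{1/2\}\cup\{1-a(S): S\subset A,\ S\cup\{j\}\text{ present}\}\bigr).
\end{equation}
Moreover, if $A\ne\emptyset$, then $\min_j a_j\le1/3$.
\end{Lemma}

\begin{proof}
Sets of weight less than $1$ are missing, so $A$ is admissible. The inequality $\ge$ in \eqref{outer} is clear. Some tight set $T$ contains $j$. Either $T\setminus\{j\}\subset A$, or $T$ has a second element outside $A$, which forces $a_j=1/2$. This gives equality.

Suppose that all $a_j>1/3$. Then tight sets have at most two elements, and replacing every $a_j\neq 1$ by $1/2$ preserves all tight equations. By uniqueness this does not change $a$, so $A=\emptyset$.
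\end{proof}

\begin{Lemma}\label{givenA}
Let $|A|=k$. Conditionally on $A$ being admissible, the expected number of basic vectors with $A(a)=A$ is at most $\exp(Ck\log^2(k+2))$.
\end{Lemma}

\begin{proof}
By \eqref{outer}, such a vector is determined by its restriction to $A$, so we may assume $k\ge1$. Let $t\in[k]$ be the largest size of a subset of $A$ all of whose subsets are missing. Every $S\subset A$ with $a(S)<1$ has $|S|\le t$. Hence a tight set has at most $t+1$ elements in $A$, and it has at most two elements outside $A$.

In each tight equation, replace every $a_j$ with $j\notin A$ by a fixed expression attaining the maximum in \eqref{outer}. The new equation says that a sum of at most $4t$ terms $\pm a_i$, $i\in A$, equals a multiple of $1/2$, necessarily of absolute value at most $2t$. The new system has a unique solution, because any solution extends, by the same expressions, to a solution of the tight equations. So $k$ of the new equations determine $a$, and the number of basic vectors with $A(a)=A$ is at most
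$$\bigl((2k+1)^{4t}(8t+1)\bigr)^k\le\exp(Ckt\log(k+2)).$$
This settles bounded $k$. For large $k$, let $t_0=\lceil3\log_2k\rceil+1$. A set of size $t_0$ has at least $k^3$ subsets with three or more elements. So the conditional probability of $t\ge t_0$ is at most $k^{t_0}q^{k^3}$. Since $t\le k$, this event contributes at most $1$ to the expectation. Outside it we have the required bound.
\end{proof}

For admissible $A$, let $B$ be the set of $j\notin A$ such that $\{j\}$ and all $\{i,j\}$, $i\in A$, are missing. We define a vector $a^A$ by giving weight $1/3$ to the elements of $A$, weight $1/2$ to those of $B$, weight $1$ to those $j$ for which $\{j\}$ is present, and weight $2/3$ to all others.

\begin{Lemma}\label{standard}
Let $k$ be the largest integer with $nq^{k+1}\ge\log n$, and let $|A|=k$. Conditionally on $A$ being admissible, $a^A$ is basic whp.
\end{Lemma}

\begin{proof}
By construction, all present sets have weight at least $1$. Present triples in $A$ and present pairs in $B$ are tight. Every $j\notin A\cup B$ lies in a tight set $\{j\}$ or $\{i,j\}$ with $i\in A$. So it is enough that the present triples in $A$ span $\RR^A$ and the present pairs in $B$ span $\RR^B$.

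The first property holds if, for any two $i,i'\in A$, some pair $S\subset A\setminus\{i,i'\}$ has both $S\cup\{i\}$ and $S\cup\{i'\}$ present. Indeed, the span then contains all $e_i-e_{i'}$ and a vector with nonzero coordinate sum. This fails with probability at most $k^2(1-p^2)^{\binom{k-2}2}=o(1)$. In the same way, given $B$, the second property fails with probability at most $|B|^2(1-p^2)^{|B|-2}$. Finally, $|B|$ is binomial with mean $(n-k)q^{k+1}\to\infty$.
\end{proof}

\begin{Theorem}\label{constfacets}
For fixed $0<p<1$, whp $f(P_{n,p})=2^n n^{(1/2+o(1))\log_{1/q}n}$.
\end{Theorem}

\begin{proof}
By Lemmas~\ref{structure} and~\ref{givenA},
$$\EE f(P)\le 2n+2^n\sum_{k=0}^n n^kq^{k^2/2}e^{Ck\log^2(k+2)} .$$
For each $\varepsilon>0$ the last factor is at most $C_\varepsilon e^{\varepsilon k^2}$. Maximizing the resulting quadratic exponent over $k$ shows that the sum is at most $n^{(1/2+o(1))\log_{1/q}n}$. Markov's inequality gives the upper bound.

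For the lower bound, take $k=(1+o(1))\log_{1/q}n$ from Lemma~\ref{standard}. Let $Y_v$ be the number of admissible $k$-sets $A$ at $v$ for which $a^A$ is basic. Then
$$\EE Y_v=(1-o(1))\binom nk q^{1+\binom{k+1}2}=n^{(1/2+o(1))\log_{1/q}n}.$$
We have $Y_v\le n^k$, and $Y_v$ depends only on the points within Hamming distance $3$ of $v$. So $\Var\sum_vY_v\le2^n(n+1)^6n^{2k}=o(4^n)$, and whp $\sum_v Y_v$ is at least half of its mean. Since $a^A$ is strictly positive, $v$ is its only minimizer on the cube. Hence different pairs $(v,A)$ give different active cuts.
\end{proof}

\begin{Corollary}
Almost every $0/1$-polytope in $\RR^n$ has $2^nn^{(1/2+o(1))\log_2n}$ facets.
\end{Corollary}

\section{Volume of $P_{n,p}$ for constant $p$}\label{s4}

We compute the volume by subtracting from the cube one simplex for each missing vertex. Dinu and Vodi\v{c}ka \cite[Section~3]{DV} use this technique when the missing vertices are those of odd weight, and there all the simplices are unit simplices. Here the simplices have different sizes and overlap, and there are further cuts. We show that the overlaps and the further cuts are negligible.

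We keep the notation of Section~\ref{s3}. For a missing vertex $v$, placed at the origin, let
$$\Delta_v=\Bigl\{x\in\RR^n_{\ge0}:\sum_{\{j\}\text{ present}}x_j+\frac12\sum_{\{j\}\text{ missing}}x_j<1\Bigr\}.$$
This simplex is disjoint from $P$. Its volume is $2^{d(v)}/n!$, where $d(v)$ is the number of missing neighbours of $v$. Put $X=\sum_{v\notin V}2^{d(v)}$.

\begin{Lemma}\label{corners}
The set $[0,1]^n\cap\bigcup_{v\notin V}\Delta_v$ has volume $(1-o(1))X/n!$, and whp $X=(1+o(1))q(2+2q)^n$.
\end{Lemma}

\begin{proof}
For each $j$, the points with $x_j\ge1/2$ make up at most a fraction $(3/4)^n$ of $\Delta_v$. After deleting them for all $j$, we are left with a subset of the cube of side $1/2$ at $v$. These cubes have disjoint interiors, which proves the first claim.

We have $\EE X=q2^n(1+q)^n$. The terms of $X$ for two vertices at distance more than $2$ are independent, so $\Var X\le(n+1)^22^n(1+3q)^n$. Since $1+3q<2(1+q)^2$, Chebyshev's inequality proves the second claim.
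\end{proof}

\begin{Lemma}\label{deepcuts}
The union of the cuts given by basic vectors with $A(a)\ne\emptyset$ meets $[0,1]^n$ in a set of expected volume $o((2+2q)^n/n!)$.
\end{Lemma}

\begin{proof}
Fix $v$, a set $A$ of size $k\geq1$, and $i\in A$. For $j\notin A$ let $\hat a_j=1$ if $\{j\}$ is present, $\hat a_j=2/3$ if $\{j\}$ is missing and $\{i,j\}$ is present, and $\hat a_j=1/2$ otherwise. Every basic vector with $A(a)=A$ and $a_i\le1/3$ satisfies $a_j\ge\hat a_j$. Inside the cube, all these cuts therefore lie in the single set $\{\sum_{j\notin A}\hat a_jx_j\le1\}$. Its volume is at most $\prod_j\hat a_j^{-1}/(n-k)!\le n^k\prod_j\hat a_j^{-1}/n!$.

The variables $\hat a_j^{-1}$ are independent of each other and of the admissibility of $A$. Their mean is $p+\frac32pq+2q^2=1+q-pq/2$. By Lemma~\ref{structure} it suffices to sum over $v$, $A$ and $i$. We get at most
$$\frac{(2+2q-pq)^n}{n!}\sum_k kn^{2k}q^{k^2/2}=\frac{(2+2q-pq)^n}{n!}e^{O(\log^2n)}.\qedhere$$
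\end{proof}

\begin{Theorem}\label{constvolume}
For fixed $0<p<1$, whp $\vol P_{n,p}=1-(1+o(1))q(2+2q)^n/n!$.
\end{Theorem}

\begin{proof}
If $\dim P=n$, every point of $[0,1]^n\setminus P$ satisfies $a\cdot x<1$ for a basic vector $a$ at some $v$. If $A(a)=\emptyset$, the point lies in $\Delta_v$ by \eqref{outer}. Now apply Lemma~\ref{corners}, Lemma~\ref{deepcuts} and Markov's inequality.
\end{proof}

\begin{Corollary}
Almost every $0/1$-polytope in $\RR^n$ has lattice volume $n!-(1/2+o(1))3^n$.
\end{Corollary}

\section{Facets of $P_{n,p}$ for small $p$}\label{s5}

The caps are now too large to be listed. We round the normal vector of a cut and count the possible results. The rounding must be coarse enough to leave few possibilities, and fine enough not to enlarge the cap by more than a constant factor. The difficulty is that a normal vector close to, say, $(1,\dots,1)$ can have a whole layer of the cube just beyond its hyperplane. So we group nearly equal coefficients, and round only their differences, at a scale adapted to the cut.

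Define $D$, $\rho\in(0,1/2]$, $L_0$, $\ell_0$ and $\kappa$ by
$$nh(\rho)=D=\max\{\log(1/p),\log^{12}n\},\quad L_0=\log\frac Nn,\quad \ell_0=\log(2+L_0),\quad \kappa=\min\{L_0,\rho n\}.$$
Then $\rho n\ge c\log^{11}n$, and hence $\kappa\ge c\ell_0^{11}$. For a cut whose cap has $M$ points we put
$$L=\log(2^n/M),\qquad \ell=\log L,\qquad K=\ell^3,\qquad \nu=pM/n=e^{L_0-L}.$$
The cut is \emph{small} if $L\ge L_*$. Here $L_*$ is an absolute constant, large enough for Lemmas~\ref{tight}--\ref{types}.

Write a small cut as $\{a\cdot x\le b\}$ with $a\ge0$ and $b>0$. We have $b<\frac12\sum a_j$, since otherwise $M\ge2^{n-2}$. So we can multiply $(a,b)$ by a positive number to achieve
$$\sum_ja_j\pi_j=b,\qquad\text{where }\pi_j=1/(1+e^{a_j}).$$
Let $\mu$ be the product measure on $Q$ with means $\pi_j$, and let $H=H(\pi)$. This change of measure is the one used in \cite{DFM,BP}. We have
\begin{equation}\label{tilt}
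\mu(x)=e^{-H-(a\cdot x-b)}.
\end{equation}
In particular, the closed halfspace contains at most $e^H$ points of $Q$. Thus $n\log2-H\le L$, and \eqref{hfacts} gives
\begin{equation}\label{energy}
\sum_j\min(a_j^2,1)\le CL.
\end{equation}

\begin{Lemma}\label{tight}
For a small cut, $M\ge e^{H-C\ell^2}$.
\end{Lemma}

\begin{proof}
By \eqref{tilt} it is enough to prove that $\mu(-C\ell^2\le a\cdot x-b<0)\ge L^{-C}$. Let $G=\{j:\pi_j<L^{-2}\}$. By \eqref{energy}, $|G|\le CL$. So $x$ vanishes on $G$ with probability at least $1/2$, and $\beta=\sum_{j\in G}a_j\pi_j\le1$. On this event $a\cdot x-b=Z-\beta$, where $Z=\sum_{j\notin G}a_j(x_j-\pi_j)$ is independent of the event. The terms of $Z$ are bounded by $2\ell$, and $\sigma^2=\Var Z\le CL$ by \eqref{energy}.

If $\sigma=0$, then $\beta=b>0$ and we are done. If $\sigma\ge20\ell$, the Berry--Esseen theorem gives $\mu(-20\ell\le Z<0)\ge c\ell/\sigma$, which suffices.

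Let $0<\sigma<20\ell$. For $j\notin G$ we have $a_j^2\le2L^2\sigma^2$, so $\EE Z^4\le3L^2\sigma^4$. By H\"older's inequality and $\EE Z=0$,
$$\sigma^3/(\EE Z^4)^{1/2}\le\EE|Z|\le2\sigma\,\mu(Z<0)^{1/2}.$$
Hence $\mu(Z<0)\ge1/(12L^2)$. On the other hand, Bernstein's inequality gives $\mu(Z<-C\ell^2)\le L^{-3}$.
\end{proof}

We now choose the scale. Call $j$ \emph{rare} if $\pi_j<K/L$. Divide the other coordinates into bins $B_k$, $0\le k\le\ell$, according to $k=\lfloor a_j\rfloor$. Let $c_0=0$, and for $k\ge1$ let $c_k$ be a median of $a$ on $B_k$. For $j\in B_k$ put $d_j=a_j-c_k\in[-1,1]$.

\begin{Definition}
The \emph{scale} of a small cut is the largest $s\in(0,1]$ such that
\begin{equation}\label{scale}
\sum_{j\text{ not rare}}\pi_j\min(1,d_j^2/s^2)\ge K,
\end{equation}
and it is $s=0$ if there is no such number. A cut is \emph{degenerate} if it is small and $s=0$. All other cuts are \emph{regular}.
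\end{Definition}

The reflections and the medians are fixed once for each cut. If $0<s<1$, equality holds in \eqref{scale}. Let $R$ consist of the rare coordinates and those with $|d_j|>s$. From \eqref{energy} and the definition of $s$ we get, in all cases,
\begin{equation}\label{Rsmall}
\sum_{j\in R}\pi_j\le CK,\qquad |R|\le CL.
\end{equation}

The next lemma is a local tail estimate. For related inequalities on biased halfspaces, see \cite{KK}.

\begin{Lemma}\label{regularity}
Let $F(u)=|\{x\in Q:a\cdot x\le u\}|$. For a small cut with $s>0$ we have $F(b+ts)\le Ce^{Ct}M$ for all $t\ge0$.
\end{Lemma}

\begin{proof}
We define \emph{moves}, which are involutions of $Q$ acting on disjoint sets of coordinates. For $j\in B_0$ we flip $x_j$, and this move has \emph{gap} $a_j$. In $B_k$, $k\ge1$, we pair the $i$-th lightest coordinate $j$ with the $i$-th heaviest coordinate $j'$ and exchange them. This move has gap $|a_j-a_{j'}|=|d_j|+|d_{j'}|$. An unpaired coordinate has $d_j=0$. All gaps are at most $1$, and we discard the moves of gap $0$.

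For a move $\omega$ with gap $g_\omega$, let $u_\omega=g_\omega/s$ and $Y_\omega(x)=(a\cdot x-a\cdot\omega(x))/s\in\{0,\pm u_\omega\}$. These variables are independent under $\mu$. Let $r_\omega=\mu(Y_\omega>0)$. Then $\mu(Y_\omega<0)=e^{g_\omega}r_\omega\le3/4$, and $r_\omega\ge c\pi_j$ for each coordinate $j$ of the move. By \eqref{scale},
$$\sum_\omega r_\omega\min(1,u_\omega^2)\ge cK.$$
Every term is at most $1$. So we can form at least $cK$ disjoint groups of moves, each contributing between $1$ and $2$ to this sum, such that within a group either all $u_\omega>1$ or all $u_\omega\le1$. Applying all moves of a group is an involution, which lowers $a\cdot x$ by $sY$, where $Y=\sum Y_\omega$. We claim that $\mu(Y\ge1/2)\ge c$ for each group.

Suppose that all $u_\omega>1$. With probability at least $c$ no $Y_\omega$ is negative. Given this, some $Y_\omega$ is positive with probability at least $1-1/e$, and the claim follows.

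Suppose that all $u_\omega\le1$. Since $g_\omega\le u_\omega$, we have
$$|\EE Y_\omega|\le2r_\omega u_\omega^2\le\Var Y_\omega\le4r_\omega u_\omega^2 .$$
Hence $\EE Y^2\ge1$ and $\EE Y^4\le C$. The Paley--Zygmund and Markov inequalities give $\mu(1/2\le|Y|\le C)\ge c$. The involution changes the sign of $Y$ and multiplies $\mu(x)$ by $e^{sY}$, so the claim follows again.

The groups are independent. So outside a set $E$ with $\mu(E)\le e^{-cK}$, every $x$ is lowered by at least $s/2$ by a proportion at least $c$ of the involutions. Double counting, together with \eqref{tilt} and Lemma~\ref{tight}, gives
$$F(u)\le CF(u-s/2)+e^{u-b}e^H\mu(E)\le CF(u-s/2)+e^{u-b}M .$$
We iterate this inequality, starting from $F(b-s/2)\le M$ and using $s\le1$.
\end{proof}

For $j\in B_k\setminus R$ put $\delta_j=(e^k/n)^{1/2}$. Since $ce^{-k}\le\pi_j\le e^{-k}$ and $\pi_j\ge K/L\ge K/n$, we have
\begin{equation}\label{delta}
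\pi_j\delta_j^2\le1/n,\qquad\delta_j^2\le1/K,\qquad 1/\delta_j\le C\sqrt{n\pi_j}.
\end{equation}
Let $\psi(x)=\sum_{j\notin R}\delta_j^2x_j$. We first round the coordinates in $R$.

\begin{Lemma}\label{rank}
For a small cut there are a vector $a'$ with $0\le a'\le a$ and a partition of $Q$ into \emph{good} and \emph{bad} points with the following properties.
\begin{enumerate}
\item[(a)] We have $a'=a$ outside $R$, and $a'$ takes at most $C\ell^4$ values on $R$.
\item[(b)] Good points have $\psi(x)\le C$. For every nonincreasing $\varphi\ge0$ we have $\sum_{x\text{ good}}\varphi(a'\cdot x)\le2\sum_{x\in Q}\varphi(a\cdot x)$.
\item[(c)] We have $\sum_{x\text{ bad}}e^{2\psi(x)-(a'\cdot x-b)}\le M$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\chi(x)=K\psi(x)+\sum_{j\in R}x_j$. Call $x$ good if $\chi(x)\le C_1K$, where the constant $C_1\ge1$ is chosen below. Put $\eta=1/(2C_1K)$. Relabel the coordinates so that $R=[r]$ and $a_1\le\dots\le a_r$. For $j\in R$ let $j^*\le j$ be the largest number of the form $\lceil(1+\eta)^i\rceil$ with $i\ge0$ an integer, and set $a'_j=a_{j^*}$. Then $j^*\ge(1-\eta)j$, and (a) follows from \eqref{Rsmall}.

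Consider the $r\times r$ matrix whose $(j,i)$ entry is the length of
$$[(1-\eta)(j-1),(1-\eta)j]\cap[i-1,i].$$
Its row sums are $1-\eta$, its column sums are at most $1$, and the entry vanishes for $i>j^*$. It is dominated by a doubly stochastic matrix. By Birkhoff's theorem there is a random permutation $\tau$ of $R$ such that, for each $j$, we have $a_{\tau(j)}\le a'_j$ with probability at least $1-\eta$. A good point has at most $1/(2\eta)$ ones in $R$, so $a\cdot\tau(x)\le a'\cdot x$ with probability at least $1/2$. Since $\tau$ permutes $Q$, we obtain (b).

In the same way, $(1-\eta)\sum_{j\in R}\varphi(a'_j)\le\sum_{j\in R}\varphi(a_j)$. Let $\mu'$ be the probability measure proportional to $e^{-a'\cdot x}$. Taking $\varphi(u)=1/(1+e^u)$ and using \eqref{Rsmall}, we see that the means of $\mu'$ on $R$ sum to at most $CK$. Taking $\varphi(u)=\log(1+e^{-u})$, for which $\varphi(a_j)\le2\pi_j$, we get
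$$\sum_xe^{-(a'\cdot x-b)}\le e^{C\eta K}\sum_xe^{-(a\cdot x-b)}\le Ce^H .$$
By \eqref{delta} and the bound on the means, $\EE_{\mu'}e^{\chi}\le e^{C_2K}$, with $C_2$ independent of $C_1$. Bad points satisfy $2\psi\le\chi/2\le\chi-C_1K/2$. For $C_1=2C_2+2$, the sum in (c) is therefore at most $Ce^{H-K}$. This is at most $M$ by Lemma~\ref{tight}.
\end{proof}

Outside $R$ we use randomized rounding \cite{RT}, which was also applied to normal vectors of random hyperplanes in \cite{Ti}. If $s>0$, we round each $d_j/(s\delta_j)$, independently and without bias, to an adjacent integer $z_j$. If $s=0$, we put $z_j=0$. Define
$$\tilde a_j=c_k+s\delta_jz_j\quad(j\in B_k\setminus R),\qquad\tilde a_j=a'_j\quad(j\in R).$$
Then $\tilde a=a'+s\xi$, where the $\xi_j$ are independent and centered, $|\xi_j|\le\delta_j$ outside $R$, and $\xi_j=0$ on $R$. By the Cauchy--Schwarz inequality and Hoeffding's lemma, for all $x\in Q$ and $\lambda\in\RR$,
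\begin{equation}\label{noise}
\EE|\xi\cdot x|\le\sqrt{\psi(x)},\qquad\EE e^{\lambda\xi\cdot x}\le e^{\lambda^2\psi(x)}.
\end{equation}

The \emph{type} of an outcome $\tilde a$ consists of the reflections used for the cut and one symbol for each coordinate. For $j\in R$ the symbol is the position of $a'_j$ among the values of $a'$ on $R$. For $j\in B_k\setminus R$ it is the pair $(k,z_j)$. Put $\Lambda=\sqrt\kappa\,(\nu+\nu^{-1/2})$.

\begin{Lemma}\label{types}
The small cuts with a given $M$ produce at most $(C\Lambda)^n$ types. Those with $s<1$ produce at most $(C\ell^4)^n$ types.
\end{Lemma}

\begin{proof}
We repeatedly use the following bound. If the symbols have nonnegative costs, then the number of words of length $n$ with total cost at most $CnT$ is at most $e^{Cn}\bigl(\sum_{\text{symbols}}e^{-\text{cost}/T}\bigr)^n$.

Let $s<1$. Then $\sum|z_j|\le Cn\sqrt K$. For $s>0$ this follows from \eqref{delta}, equality in \eqref{scale} and the Cauchy--Schwarz inequality. Give $(k,z)$ the cost $|z|$, and give the symbols on $R$ the cost $0$. With $T=\sqrt K$ we get at most $(C\ell^4+C\ell\sqrt K)^n\le(C\ell^4)^n$ types. Since $L\le L_0+1/\nu$, we have
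\begin{equation}\label{Lbound}
\sqrt L\le C\sqrt{L_0}\,(\nu+\nu^{-1/2}).
\end{equation}
Also $\ell^4\le C\sqrt L$ and $\ell^4\le\sqrt{\rho n}$. Hence $\ell^4\le C\Lambda$.

Let $s=1$. Give $(0,z)$ the cost $|z|$. For $k\ge1$ only symbols $(k,z)$ with $|z|\le\sqrt{ne^{-k}}+1$ occur, and we give them the cost $\sqrt{ne^{-k}}$. The symbols on $R$ again cost $0$. For every $u\ge0$ there are at most $C(u+\ell^4)$ symbols of cost at most $u$. The total cost of a type is at most $n+C\sqrt n\,S$, where $S=\sum_j\min(a_j,1)\sqrt{\pi_j}$. So we can conclude with $T=\Lambda$ once we show that $S\le C\sqrt n\,\Lambda$.

If $\kappa=L_0$, this follows from \eqref{Lbound}, since \eqref{energy} gives $S\le C\sqrt{nL}$. Let $\kappa=\rho n$. By \eqref{hfacts}, $\sqrt{\pi_j}\le\sqrt\rho\,(1+Ch(\pi_j)/h(\rho))$, so $S\le n\sqrt\rho\,(1+CH/D)$. Lemma~\ref{tight} gives $H\le\log(\nu n/p)+C\log^2n\le CD(1+\nu)$, which finishes the proof.
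\end{proof}

For an active cut, let $m$ denote the number of points of $V$ on its boundary.

\begin{Lemma}\label{regular}
There is an absolute constant $\gamma>0$ such that, for each $M$, the expected sum of $e^{2\gamma m}$ over the active regular cuts with cap size $M$ is at most $(C\sqrt\kappa\,e^{-\nu/4})^n$.
\end{Lemma}

\begin{proof}
A \emph{frame} of a cut is an ordered $n$-tuple of points of $Q$ spanning its boundary. We claim that the regular cuts with cap size $M$ have at most $(C\Lambda M)^n$ frames in total, and that each of them has at most $CM$ points of $Q$ on its boundary. If the cuts are not small, then $2^n\le CM$ and both claims are trivial. For small cuts the second claim follows from Lemma~\ref{regularity}, and we prove the first.

Let $\alpha\ge1$ be a constant exceeding the constant in the exponent of Lemma~\ref{regularity}. For $x\in Q$ put
$$t(x)=\lceil(\tilde a\cdot x-b)_+/s\rceil,\qquad w(x)=\begin{cases}e^{\psi(x)-\alpha t(x)}&\text{if }t(x)\le n,\\0&\text{otherwise.}\end{cases}$$
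If $x$ is on the boundary, then $(\tilde a\cdot x-b)/s\le\xi\cdot x\le n$. Averaging over the rounding and using \eqref{noise}, we get
$$\EE\log w(x)\ge\psi(x)-\alpha\bigl(1+\sqrt{\psi(x)}\bigr)\ge-C .$$
For good $x$, \eqref{noise} gives $\EE w(x)\le C\exp(-\alpha(a'\cdot x-b)_+/s)$. By Lemma~\ref{rank}(b) and Lemma~\ref{regularity}, these numbers sum to at most $CM$. For bad $x$ we use $\alpha t(x)\ge\tilde a\cdot x-b$ to get $\EE w(x)\le e^{2\psi(x)-(a'\cdot x-b)}$. By Lemma~\ref{rank}(c), these numbers sum to at most $M$. Thus $\EE\sum_xw(x)\le CM$.

Let $\bar w$ be the probability measure proportional to $w$. By Jensen's inequality, every frame $(x^1,\dots,x^n)$ has $\EE\sum_i\log\bar w(x^i)\ge-n\log(CM)$. So some outcome of the rounding satisfies $\prod_i\bar w(x^i)\ge(CM)^{-n}$. A fixed probability measure satisfies this for at most $(CM)^n$ tuples. By Lemma~\ref{types}, it remains to check that each type gives at most $2^n$ functions $w$.

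The type determines $\psi$. It also determines a partition of $[n]$ into the sets $B_k\setminus R$ and the level sets of $a'$ on $R$. Let $u(x)$ list the number of ones of $x$ in each part, and let $v_k(x)=\sum_{j\in B_k\setminus R}z_jx_j$. Then
$$(\tilde a\cdot x-b)/s=\theta\cdot(1,u(x))+\sum_k(e^k/n)^{1/2}v_k(x)$$
for some $\theta\in\RR^d$, where $d\le C\log^4n$. As $|z_j|\le\sqrt n+1$, the pair $(u(x),v(x))$ takes at most $n^{Cd}$ values. So the function $\min(t,n+1)$ is determined by the face containing $\theta$ in a fixed arrangement of $n^{Cd}$ hyperplanes in $\RR^d$. There are at most $n^{Cd^2}\le2^n$ faces. This proves the claim.

An active cut has at least $n!$ frames in $V$, and a frame belongs to at most two cuts. The frame, the cap and the other boundary points are disjoint sets. So the expectation in the lemma is at most
$$\frac{(C\Lambda Mp)^n}{n!}\,e^{-pM}\,e^{2\gamma n}\exp\bigl(CpM(e^{2\gamma}-1)\bigr)\le(C\Lambda\nu e^{-\nu/2})^n,$$
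if $\gamma$ is small enough. Finally, $\Lambda\nu=\sqrt\kappa\,(\nu^2+\nu^{1/2})\le C\sqrt\kappa\,e^{\nu/4}$.
\end{proof}

\begin{Lemma}\label{degenerate}
For each $M$, the expected number of active degenerate cuts with cap size $M$ is at most $(C\ell_0^4e^{-\nu/4})^n$.
\end{Lemma}

\begin{proof}
Here $\tilde a=a'$. Let $J=\{j:a'_j<a_j\}$ and
$$U=\{x\in Q:a'\cdot x<b\},\qquad W=\{x\in Q:a'\cdot x=b,\ x_j=0\text{ for all }j\in J\}.$$
The set $W$ lies on the boundary of the cut, and all other boundary points of $Q$ lie in $U$. Lemma~\ref{rank}(b),(c) give $|U|\le3M$. Given the type, the arrangement argument above leaves at most $2^n$ possibilities for the sign pattern of $a'\cdot x-b$. There are at most $2^n$ sets $J$. So at most $(C\ell^4)^n$ pairs $(U,W)$ occur, by Lemma~\ref{types}.

The boundary of an active cut is spanned by $W$ together with at most $n$ points of $U\cap V$. These points are not in the cap. Hence the expectation is at most
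$$(C\ell^4)^n\sum_{r\le n}\frac{(3pM)^r}{r!}\,e^{-pM}\le(C\ell^4)^n\,6^ne^{-pM/2}.$$
This proves the lemma if $L\le2L_0$.

Let $L>2L_0$, so that $\nu\le e^{-L/2}$. By Lemma~\ref{tight}, $|U\cup W|\le Me^{C\ell^2}$. The boundary is spanned by $n$ points of $V\cap(U\cup W)$. So the expectation is at most $(C\ell^4\nu e^{C\ell^2})^n\le C^n$, which suffices because $\nu\le1$.
\end{proof}

The lower bound rests on a comparison of volumes. Arguments of this kind, with surface area in place of volume, appear in \cite{BP,GGM1,Fr}.

\begin{Lemma}\label{cover}
Suppose that $p\le\exp(-\log^{12}n)$ and that $\kappa$ exceeds a large absolute constant. Then whp every active cut has $m\le ne^{C\ell_0^2}$, and
$$\sum_{\text{active cuts}}\bigl(\log(2m/n)\bigr)^{n/2}\ge(c\kappa)^{n/2}.$$
\end{Lemma}

\begin{proof}
There are at most $2^n$ values of $M$. By Lemmas~\ref{regular} and~\ref{degenerate}, the expected number of active cuts with $\nu\ge L_0$ is at most $(C\sqrt{L_0}\,e^{-L_0/4})^n=o(1)$. A cut with $\nu<L_0$ has $L>L_0-\log L_0$. So it is small, and Lemma~\ref{tight} gives
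$$H\le n\log2-L+C\log^2L\le H_0:=n\log2-L_0+C_3\ell_0^2$$
for a constant $C_3\ge1$.

Such a cut has at most $e^{H_0}$ points of $Q$ on its boundary. Let $r=\lceil e^2pe^{H_0}\rceil=\lceil e^2ne^{C_3\ell_0^2}\rceil\ge nL_0$. The probability that at least $r$ of these points are in $V$ is at most $e^{-r}$. That $V$ spans the boundary is witnessed by $n$ points, and the cap is disjoint from the boundary. So by the van den Berg--Kesten inequality, the conditional probability of $m\ge n+r$, given that the cut is active, is at most $e^{-nL_0}$. The expected number of active cuts is at most $(C\sqrt{L_0})^n$, and the first claim follows.

We now have $D=\log(1/p)$. Write $|y|=\sum_jy_j$. By \eqref{hfacts}, the expected number of $x\in V$ with $|x|\le\rho n/2$ is at most $pe^{nh(\rho/2)}\le e^{-cD}$. So we may assume that there is no such point, that $\dim P=n$, and that all active cuts have $\nu<L_0$.

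Every $y\in[0,1]^n$ with $H(y)>H_0$ lies in $P$. Otherwise $a\cdot y<b$ for an active cut, in its own coordinates. Gibbs' inequality for the product measure with mean $y$, together with \eqref{tilt}, would then give $H(y)\le H+a\cdot y-b\le H_0$.

If $\rho\le1/8$, let $\Omega=[2\rho,3\rho]^n$. On this box $H(y)\ge(1+c)D>D+\log n+C_3\ell_0^2=H_0$. If $\rho>1/8$, let $\Omega=[\frac12-\sqrt{L_0/(8n)},\frac12]^n$. On this box $H(y)\ge n\log2-L_0/2>H_0$. In both cases
$$\Omega\subset P,\qquad\vol\Omega\ge(c\rho\kappa/n)^{n/2},\qquad|y|\le4\rho n\ \text{ for }y\in\Omega .$$

Let $y\in\Omega$. Since $0\notin P$, the segment from $0$ to $y$ enters $P$ through a facet whose inequality is violated by $0$. This facet corresponds to an active cut, and $y$ is a nonnegative combination of its $m$ vertices $x$. As $|y|\le4\rho n$, the point $y$ lies in the convex hull of $0$ and the $m$ points $4\rho n\,x/|x|$. Their Euclidean norms are $4\rho n/\sqrt{|x|}\le6\sqrt{\rho n}$. By Theorem~\ref{fewvertices},
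$$(c\rho\kappa/n)^{n/2}\le\sum_{\text{active cuts}}\bigl(C\rho\log(2m/n)/n\bigr)^{n/2},$$
which is the second claim.
\end{proof}

\begin{Theorem}\label{smallfacets}
Let $N\ge2n$. Then $f(P_{n,p})\le(C\kappa)^{n/2}$, in expectation and whp. If moreover $p\le\exp(-\log^{12}n)$, then $f(P_{n,p})\ge(c\kappa)^{n/2}$, in expectation and whp.
\end{Theorem}

\begin{proof}
We sum Lemmas~\ref{regular} and~\ref{degenerate} over the at most $2^n$ values of $M$. Since $\ell_0^4\le C\sqrt\kappa$, this gives the upper bound in expectation. By Markov's inequality, whp there are at most $(C\ell_0^4)^n$ active degenerate cuts, and
$$(*):\qquad\sum_{\text{active regular cuts}}e^{2\gamma m}\le(C\kappa)^{n/2}.$$
In particular, the upper bound holds whp.

It suffices to prove the lower bound whp. If $\kappa$ is at most a given constant, the bound holds for small $c$ as soon as $\dim P=n$. So let $\kappa$ be large, and consider the sum in Lemma~\ref{cover}. The degenerate cuts contribute at most $(C\ell_0^5)^n\le(C\kappa^{5/11})^n$, which is less than half of its lower bound. We also have $(\log(2m/n))^{n/2}\le C^ne^{\gamma m}$. Therefore
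$$(**):\qquad\sum_{\text{active regular cuts}}e^{\gamma m}\ge(c\kappa)^{n/2}.$$
By $(*)$, $(**)$ and the Cauchy--Schwarz inequality, the number of active regular cuts is at least $(c\kappa)^n/(C\kappa)^{n/2}$. This is the required bound.
\end{proof}

\begin{Corollary}
Fix $0<\varepsilon<1$. In expectation and whp, the number of facets of $P_{n,p}$ is
$$\bigl(\Theta(\log(N/n))\bigr)^{n/2}\ \text{ for }2n\le N\le2^{(1-\varepsilon)n},\qquad\bigl(\Theta(n^\varepsilon/\log n)\bigr)^{n/2}\ \text{ for }p=e^{-n^\varepsilon},$$
with implied constants depending only on $\varepsilon$. In particular, it is $(\Theta(\log\log n))^{n/2}$ for $N=n\log n$ and $(\Theta(\log n))^{n/2}$ for $N=n^2$.
\end{Corollary}

\end{document}
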